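\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Frac}{\operatorname{Frac}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
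\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}

\title{Unramified solvable extensions of quadratic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The unramified inverse Galois problem asks whether every finite group is the Galois group of an everywhere unramified extension of a quadratic field. We solve this problem for all solvable groups over every global function field, with no condition on the size or characteristic of the constant field. We also show, for every $q$, that each solvable group whose moment is predicted by the non-abelian Cohen--Lenstra--Martinet heuristics occurs for infinitely many totally real $\Gamma$-extensions of $\F_q(t)$, provided that one such extension exists. The proof uses towers of rational function fields in which first cohomology groups become infinite while obstruction groups stay finite.
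\end{abstract}

\maketitle

\section{Introduction}

In 1970, Uchida \cite{Uchida} and Yamamoto \cite{Yamamoto} constructed, for each $n$, infinitely many quadratic number fields with an $A_n$-extension unramified at all finite places. A folklore conjecture, known as the unramified inverse Galois problem, asserts that every finite group $G$ is the Galois group of an unramified extension of some quadratic field (see \cite{BCG,Konig,KNS}). Although Shafarevich realized every solvable group over $\Q$, his method does not control ramification well enough to give this conjecture, even for abelian $G$. Over $\F_q(t)$, one can find such extensions by counting points on Hurwitz spaces when $q$ is large in terms of $G$. For any one field $\F_q(t)$, however, that approach reaches only finitely many groups.

In this paper, we prove the conjecture for all solvable groups over all global function fields.

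\begin{theorem}\label{T:quad}
Let $F_0$ be a global function field, $T$ a finite set of places of $F_0$, and $G$ a finite solvable group. There are infinitely many separable quadratic extensions $K/F_0$ that have an everywhere unramified Galois extension $L/K$ with group $G$, such that $L$ has the same constant field as $F_0$ and every place of $T$ splits completely in $L$.
\end{theorem}

In particular, over any given finite field, every finite solvable group is the Galois group of a geometrically connected \'etale cover of a hyperelliptic curve. The order of $G$ may be even, and it may be divisible by the characteristic.

We obtain these fields by changing variables in a given one. We call an extension $K/\F_q(t)$ \emph{totally real} if $\infty$ splits completely in it. For a separable rational function $f\in\F_q(t)$ with $f(\infty)=\infty$, let $K_f$ be the base change of $K$ along $t\mapsto f$. When $K_f$ is a field, we call it a \emph{pullback} of $K$. For example, the pullbacks of the field $y^2=h(t)$ have the form $y^2=h(f(t))$. Nothing in our argument is special to degree $2$.

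\begin{theorem}\label{T:any}
Let $K/\F_q(t)$ be a totally real extension of finite degree at least $2$, not necessarily Galois, and let $G$ be a finite solvable group. Then some pullback of $K$ has an everywhere unramified Galois extension with group $G$ that is totally real over $\F_q(t)$.
\end{theorem}

When $K$ is Galois, we can also prescribe the action of its Galois group. Let $K$ be a $\Gamma$-extension of $\F_q(t)$ and $H$ a finite group with an action of $\Gamma$. We say $H$ \emph{occurs over} $K$ if there is a totally real $H\rtimes\Gamma$-extension $L/\F_q(t)$ such that $L^H=K$ as $\Gamma$-extensions and $L/K$ is everywhere unramified.

\begin{theorem}\label{T:equiv}
Let $\Gamma$ be a non-trivial finite group and $K$ a totally real $\Gamma$-extension of $\F_q(t)$. Let $H$ be a finite group with an action of $\Gamma$ such that $[H,\Gamma]=H$. Suppose that $H$ is nilpotent, or that $H$ is solvable of order prime to $|\Gamma|$. Then $H$ occurs over infinitely many pullbacks of $K$. If $\Gamma$ is solvable, then such a $K$ exists for every $q$.
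\end{theorem}

By class field theory, it follows that every finite $\Z[\Gamma]$-module with no coinvariants is a quotient of $\Cl(\mathcal{O}_{K'})$ for infinitely many pullbacks $K'$ of $K$. Here $\mathcal{O}_{K'}$ is the integral closure of $\F_q[t]$ in $K'$.

\subsection{Embedding problems and interpretation}

The groups $H$ of order prime to $|\Gamma|$ with $[H,\Gamma]=H$ are the \emph{admissible} $\Gamma$-groups of Liu, Wood, and Zureick-Brown. Their non-abelian version of the Cohen--Lenstra--Martinet heuristics \cite[Conjecture 1.3]{LWZB} predicts, away from certain bad primes, that every admissible $H$ has a positive moment. Theorem~\ref{T:equiv} proves the existence statement underlying this prediction for solvable $H$. When $|\Gamma|$ is even, every admissible $H$ is solvable by the Feit--Thompson theorem.

There is one evident obstruction to the occurrence of $H$. The Galois group of a totally real extension of $\F_q(t)$ is generated by its inertia groups, and these must meet $H$ trivially. For nilpotent $H$, we show that no other obstruction survives all pullbacks.

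\begin{theorem}\label{T:iff}
Let $K$ be a totally real $\Gamma$-extension of $\F_q(t)$ and $H$ a finite nilpotent group with an action of $\Gamma$. Then $H$ occurs over some pullback of $K$ if and only if $H\rtimes\Gamma$ is generated by those of its subgroups that project injectively into an inertia group of $K$.
\end{theorem}

\subsection{Previous work}

Over $\Q$, the conjecture is known for particular groups and families of groups, and we refer to \cite{KNS} for an account. For a general solvable group $G$, the known constructions give unramified $G$-extensions of number fields whose degree grows with $G$ (see \cite{Konig}).

Over $\F_q(t)$ with $q$ large, much more than existence is known. Achter \cite{Achter} and Ellenberg, Venkatesh, and Westerland \cite{EVW} studied the distribution of class groups of quadratic extensions. Wood \cite{Wood} and Liu, Wood, and Zureick-Brown \cite{LWZB} computed non-abelian moments as $q\to\infty$. Landesman and Levy \cite{LL} computed the moment of each admissible $H$ for every $q$ that is prime to $|\Gamma||H|$ and larger than a constant depending on $\Gamma$ and $H$.

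For fixed $q$, Friesen \cite{Friesen} and Cardon and Murty \cite{CM} constructed quadratic function fields with an ideal class of given order. Gillibert and Levin \cite{GL} constructed curves of small gonality whose Jacobians have large torsion subgroups. The result closest to Theorem~\ref{T:quad} is that of Setayesh and Tsimerman \cite{ST}, who proved that the $\ell$-rank of the class group of a quadratic function field over a fixed prime field can be arbitrarily large. This corresponds to elementary abelian $G$. We know of no earlier result for fixed $q$ that covers all $\ell$-groups for an odd prime $\ell$.

Our proof uses several ideas from elsewhere. The reduction to split embedding problems, and the use of the Chevalley--Warning theorem to shrink a large solution until its obstruction vanishes, come from the proof of Shafarevich's theorem \cite[\S 9.6]{NSW}. Rational changes of variable were used by Ulmer \cite{Ulmer} to produce large ranks. The growth of cohomology in $\ell$-adic analytic towers goes back to Harris \cite{Harris}, and the semilinear action of Frobenius in towers of curves is studied in \cite{Asvin}. The restriction of power series to graphs of Frobenius in Lemma~\ref{L:fixed} is a device of Chai \cite{Chai}. The new input is the pair of Propositions~\ref{P:finite} and \ref{P:infinite}, which lets us run the shrinking argument without any auxiliary ramified places.

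\subsection{Further remarks}

\begin{remark}
The fields we construct form a thin set. We prove nothing about their density, and we do not determine their full class groups. We also do not treat non-solvable $G$.
\end{remark}

\begin{remark}
We use in an essential way that the absolute Galois group of $\F_q$ is procyclic. In our towers, Frobenius has much smaller order than the degree of the cover, which forces it to have many fixed vectors. We do not know an analog of this over $\Q$.
\end{remark}

\subsection{Outline of the paper}
Section~\ref{S:example} illustrates the results and the method for $\Gamma=C_2$. In Section~\ref{S:towers}, we define a tower of rational function fields for each prime $\ell$. In Section~\ref{S:semilinear}, we prove two lemmas on modules over an Iwasawa algebra. In Sections~\ref{S:finite} and \ref{S:infinite}, we show that in the limit over the tower $H^2$ is finite and $H^1$ is infinite. In Section~\ref{S:embed}, we use these facts to solve embedding problems whose kernel is an $\ell$-group. In Section~\ref{S:solvable}, we pass to solvable groups and prove the theorems above.

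\subsection{Notation}
We write $k=\F_q$ and $F=k(t)$. We let $p$ be the characteristic of $k$ and $\sigma\in\Gal(\bar k/k)$ the $q$th power map.

A \emph{$\Gamma$-extension} is a Galois extension whose group is identified with $\Gamma$. Its \emph{inertia groups} are the inertia groups over $F$ of all of its places, including the trivial group.

If $\Gamma$ acts on $H$, then $[H,\Gamma]$ is the subgroup generated by the elements $h^{-1}\gamma(h)$. Thus $[H,\Gamma]\rtimes\Gamma$ is the normal closure of $\Gamma$ in $H\rtimes\Gamma$.

We write $M^\sigma$ and $M_\sigma$ for the kernel and cokernel of $\sigma-1$ on $M$.

Sheaves are taken in the \'etale topology. For a torsion sheaf $\cG$ on $\PP^1_k$, we write $H^i(\cG)=H^i(\PP^1_k,\cG)$ and $\Hb^i(\cG)=H^i(\PP^1_{\bar k},\cG)$. These are related by the exact sequence
\begin{equation}\label{E:HS}
0\to \Hb^{i-1}(\cG)_\sigma\to H^i(\cG)\to \Hb^i(\cG)^\sigma\to 0 .
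\end{equation}

\section{Example: $\Gamma=C_2$}\label{S:example}

In this section, which is not used in the proofs, we take $K$ to be a totally real quadratic extension of $F$. The condition in Theorem~\ref{T:iff} then says that $H\rtimes C_2$ is generated by involutions outside $H$. It holds for every abelian $H$ on which $C_2$ acts by inversion, and it fails for $H=C_4$ with the trivial action. For any $G$, it holds for
$$H=\{(x,y)\in G\times G \mid xy\in [G,G]\},$$
with $C_2$ exchanging the coordinates. This $H$ surjects onto $G$, so Theorem~\ref{T:iff} already gives unramified extensions with any nilpotent group.

To see the method, let $\ell$ be odd and let $V$ be $\F_\ell$ with the sign action. Let $U\subset\PP^1$ be the complement of $\infty$ and the ramified places. A class in $H^1_c(U,V)$ gives an unramified $C_\ell$-torsor over the curve of $K$. The obstruction to lifting the class modulo $\ell^2$ lies in $H^2_c(U,V)$. These two spaces have the same dimension by \eqref{E:HS}, so finding a curve on which the first is large does not help by itself.

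In the direct limit over our tower, on the other hand, $H^1_c$ is infinite and $H^2_c$ is finite. So some non-zero class lifts modulo $\ell^2$. For the Heisenberg group of order $\ell^3$, we take many independent classes $x_i,y_i$ and a non-empty set $J$ of indices. The obstruction for the pair $\sum_{i\in J}x_i$, $\sum_{i\in J}y_i$ is $\sum_{i,j\in J}x_i\cup y_j$. This is a quadratic function of $J$ with values in a fixed finite space, so it vanishes for some $J$ by the Chevalley--Warning theorem.

\section{Towers of rational function fields}\label{S:towers}

In this section, we define the towers in which we will work. Since $\PP^1_{\bar k}$ is simply connected, and a totally real extension has constant field $k$, we have the following.

\begin{lemma}\label{L:disjoint}
Two finite Galois extensions of $\bar k(t)$ with no ramified place in common are linearly disjoint. If $K$ is a totally real $\Gamma$-extension of $F$, then its inertia groups generate $\Gamma$, and $K_f$ is a field whenever $f$ is separable and \'etale above every ramified place of $K$.
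\end{lemma}

A pullback of a totally real $\Gamma$-extension $K$ is again a totally real $\Gamma$-extension. Each of its inertia groups is contained in an inertia group of $K$, and its pullbacks are pullbacks of $K$.

From now through Section~\ref{S:embed}, we fix a prime $\ell$. We define a rational function $g$ and a finite closed set $B\subset\PP^1$ as follows.

If $\ell=p$, let $g(t)=t^q-t$ and $B=\{\infty\}$.

If $\ell\ne p$, let $\cE/k$ be the base change of an elliptic curve over $\F_p$ with $p+1$ points, which exists by \cite[Theorem 4.1]{Waterhouse}. Then $\sigma^2$ acts on the Tate module $T_\ell\cE$ as multiplication by an integer $a=\pm q$. Let $x\colon\cE\to\cE/\{\pm1\}=\PP^1$ be the quotient map, with $x(0)=\infty$. Let $g$ be the Latt\`es map defined by $g\circ x=x\circ[\ell]$, and let $B=x(\cE[2])$.

In both cases $g(\infty)=\infty$, every iterate $g^n$ is \'etale above $\PP^1\setminus B$, and $B$ consists of at most four geometric points, all defined over $\F_{q^6}$. We write $X_n$ for the copy of $\PP^1$ that is the source of $g^n$, so that we have a tower $\cdots\to X_1\to X_0=\PP^1$.

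\begin{lemma}\label{L:places}
If $s\notin B$ is a place of $F$, then the number of places of $X_n$ above $s$ tends to infinity with $n$.
\end{lemma}

\begin{proof}
Let $y\in\F_{q^d}$ be a geometric point of $s$. If $\ell=p$, the $q^n$ preimages $z$ of $y$ satisfy $(\sigma-1)^nz=y$, so $(\sigma^d-1)^{n+1}z=0$. They are therefore fixed by $\sigma^{dp^i}$ once $p^i>n$, and have degree $O(n)$.

If $\ell\neq p$, write $y=x(Q)$, and let $\phi$ be a positive power of $\sigma$ that fixes $Q$ and $\cE[\ell]$. The endomorphism $1+\phi+\dots+\phi^{\ell^n-1}$ of $T_\ell\cE$ is the product of the $n$ factors $1+\phi^{\ell^i}+\dots+\phi^{(\ell-1)\ell^i}$ for $0\le i<n$, each of which is divisible by $\ell$. If $\ell^nQ'=Q$, then $\phi Q'-Q'\in\cE[\ell^n]$, and so $\phi^{\ell^n}Q'=Q'$. Thus the $\ell^{2n}$ preimages of $y$ have degree $O(\ell^n)$.
\end{proof}

Let $\cC_n=(g^n)_*\F_\ell$ and $\cC=\varinjlim\cC_n$. For a sheaf $\cG$ of $\F_\ell$-modules on $\PP^1$, the projection formula gives
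$$H^i(\cG\otimes\cC)=\varinjlim H^i(X_n,(g^n)^*\cG).$$

Now let $K$ be a totally real $\Gamma$-extension that is unramified at $B$. Let $\Sigma$ be its set of ramified places, $S=\Sigma\cup\{\infty\}$, and $j\colon U=\PP^1\setminus S\to\PP^1$ the inclusion. Let $S_n$ and $U_n$ be the preimages of $S$ and $U$ in $X_n$. Through the surjection $\pi_1(U)\to\Gamma$, we view any finite group with an action of $\Gamma$ as a locally constant sheaf on $U$ and on each $U_n$. For a finite $\F_\ell[\Gamma]$-module $W$, we write
$$H^i(U_\infty,W)=\varinjlim H^i(U_n,W),\qquad H^i_c(U_\infty,W)=\varinjlim H^i_c(U_n,W)=H^i(j_!W\otimes\cC).$$

\section{Semilinear maps on Iwasawa modules}\label{S:semilinear}

In this section, we prove the algebraic facts needed when $\ell\ne p$. Let $\Lambda=\F_\ell[[\Z_\ell^2]]=\F_\ell[[x_1,x_2]]$, where $\gamma_i=1+x_i$ for $i=1,2$ form a basis of $\Z_\ell^2$. For $b\in\Z_\ell^\times$, let $[b]$ be the automorphism of $\Lambda$ with $\gamma_i\mapsto\gamma_i^b$. Let $a$ be any integer prime to $\ell$ with $|a|>1$.

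\begin{lemma}\label{L:fixed}
Let $\fP$ be a prime ideal of $\Lambda$ with $[a]\fP=\fP$. Then the fixed field of $[a]$ in $\Frac(\Lambda/\fP)$ is finite.
\end{lemma}

\begin{proof}
This is clear if $\fP$ is maximal. Suppose $\Lambda/\fP$ has dimension $1$, so its fraction field is a local field. If the fixed field is infinite, it contains some $y\neq0$ of positive valuation. It then contains $\F_\ell((y))$, over which the local field has finite degree. Hence $[a]$ has some finite order $m$ on $\Lambda/\fP$, and $\gamma_i^{a^m-1}=1$ there. The principal units of a local field of characteristic $\ell$ are torsion-free, so $\gamma_1=\gamma_2=1$ in $\Lambda/\fP$. This is a contradiction.

Finally, suppose $\fP=0$ and that $u/v$ is fixed by $[a]$, with $u,v\in\Lambda$. The stabilizer of $u/v$ in $\Z_\ell^\times$ is closed and infinite, so it contains $1+\ell^i$ for all large $i$. Write $x=(x_1,x_2)$, $y=(y_1,y_2)$, and $x\oplus y=(x_1+y_1+x_1y_1,\,x_2+y_2+x_2y_2)$. The power series
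$$\Phi(x,y)=u(x\oplus y)v(x)-u(x)v(x\oplus y)$$
vanishes on substituting $y=(x_1^{\ell^i},x_2^{\ell^i})$, for all large $i$. Suppose $\Phi\neq 0$, and choose a monomial $x^\alpha y^\beta$ of $\Phi$ with $|\beta|$ minimal. Let $\ell^i>|\alpha|$. If a monomial $x^{\alpha'}y^{\beta'}$ of $\Phi$ has $\alpha'+\ell^i\beta'=\alpha+\ell^i\beta$, then $\beta'\le\beta$ in each coordinate, so $(\alpha',\beta')=(\alpha,\beta)$. Thus $x^{\alpha+\ell^i\beta}$ survives the substitution, a contradiction. So $\Phi=0$. Changing variables to $z=x\oplus y$ gives $u(z)v(x)=u(x)v(z)$, and hence $u/v\in\F_\ell$.
\end{proof}

Let $z_i=\gamma_i+\gamma_i^{-1}-2=x_i^2/\gamma_i$, and let $R=\F_\ell[[z_1,z_2]]$, with maximal ideal $\fm$. Then $\Lambda$ is finite over $R$. Since $[a]z_i=a^2z_i+\cdots$ is a polynomial in $z_i$, the map $[a]$ restricts to an automorphism of $R$.

\begin{lemma}\label{L:semilinear}
Let $D$ be an Artinian $R$-module and $\psi$ an $[a]$-semilinear bijection of $D$.
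\begin{enumerate}
\item The group $D/(\psi-1)D$ is finite.
\item There is an $m\geq1$ such that $(\psi^m-1)^i$ kills $D[\fm^i]$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The dual $M=\Hom(D,\F_\ell)$ is a finitely generated $R$-module. The contragredient of $\psi$, which we also call $\psi$, is an $[a]$-semilinear bijection of $M$.

For (1), we show that $M$ has finitely many fixed vectors under each positive power of $\psi$. We use Noetherian induction on the submodules that are preserved by some power of $\psi$, and we may replace $\psi$ and $a$ by powers at any point. Suppose $M\ne0$. Let $\fp$ be maximal among the associated primes of $M$, and let $\fP$ be a prime of $\Lambda$ above $\fp$. There are finitely many choices for each, so we may assume $[a]$ preserves $\fp$ and $\fP$. The submodule $M'=M[\fp]$ is non-zero, preserved by $\psi$, and torsion-free over $R/\fp$. By induction, $M/M'$ has finitely many fixed vectors. Also, $M'$ embeds in a finite-dimensional vector space over $\Frac(R/\fp)$. Fixed vectors of a semilinear map that are independent over the fixed field are independent over the whole field. So $M'$ has finitely many fixed vectors by Lemma~\ref{L:fixed}, and hence so does $M$.

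For (2), choose $m$ so that $\psi^m$ is trivial on $M/\fm M$ and $[a^m]$ is trivial on $R/\fm^2$. The identity $(\psi^m-1)(ry)=([a^m]r-r)\psi^m(y)+r(\psi^m-1)(y)$ shows that $(\psi^m-1)\fm^iM\subset\fm^{i+1}M$. Thus $(\psi^m-1)^i$ kills $M/\fm^iM$, which is dual to $D[\fm^i]$.
\end{proof}

\section{Finiteness of the obstruction groups}\label{S:finite}

In this section, we show that $H^2_c(U_\infty,W)$ is finite. We first describe the structure of $\cC$ in each of our two cases. When $\ell\ne p$, we identify $\Lambda$ with $\F_\ell[[T_\ell\cE]]$ and take $a=\pm q$ as in Section~\ref{S:towers}.

\begin{lemma}\label{L:artinian}
Suppose $\ell\ne p$, and let $\cG$ be a constructible $\F_\ell$-sheaf on $\PP^1_k$. Then $\Hb^i(\cG\otimes\cC)$ is an Artinian $R$-module on which $\sigma^2$ is $[a]$-semilinear. The image in it of $\Hb^i(\cG\otimes\cC_n)$ is killed by $\fm^{2\ell^n}$.
\end{lemma}

\begin{proof}
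We work over $\bar k$. The sheaf $\cC_n$ consists of the $\{\pm1\}$-invariants in $(x\circ[\ell^n])_*\F_\ell$. The ring $\Lambda$ acts on the latter sheaf through translation by $\cE[\ell^n]$, and $R$ commutes with $-1$. So $R$ acts on $\cC_n$, compatibly in $n$, and $z_1^{\ell^n}$ and $z_2^{\ell^n}$ act as zero. Since $\sigma^2$ conjugates translation by $Q$ to translation by $aQ$, it acts semilinearly on cohomology. Each stalk of $\cC$ is a space of locally constant functions on at most two $T_\ell\cE$-torsors. It thus embeds in a sum of two copies of the dual of $\Lambda$, and is Artinian over $R$.

It remains to prove the following. Let $\mathcal{H}$ be a sheaf of $R$-modules on $\PP^1_{\bar k}$ with Artinian stalks, which on some dense open set comes from a discrete representation of the fundamental group. Then the cohomology of $\mathcal{H}$ is Artinian. We induct on the number of $z\in\{z_1,z_2\}$ that do not kill $\mathcal{H}$. If there are none, then $\mathcal{H}$ is constructible and has finite cohomology. Otherwise, choose such a $z$. By induction, $\mathcal{H}[z]$ and $\mathcal{H}/z\mathcal{H}$ have Artinian cohomology, and so the complex $\mathcal{H}\xrightarrow{z}\mathcal{H}$ has Artinian hypercohomology. This surjects onto $\Hb^i(\mathcal{H})[z]$. Hence $\Hb^i(\mathcal{H})$ is an $\fm$-power torsion module with finite socle, so it is Artinian.
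\end{proof}

\begin{lemma}\label{L:AS}
Suppose $\ell=p$. The restriction of $\cC$ to $\A^1$ has an exhaustive filtration $\F_p=\cC^{\le0}\subset\cC^{\le1}\subset\cdots$, whose graded pieces $N_d$ are pulled back from $\Gal(\bar k/k)$-modules. If $\cG$ is a constructible $\F_p$-sheaf on $\PP^1_k$ and $d\ge1$, then $\Hb^i(\cG\otimes N_d)_\sigma=0$ for all $i$, and $H^2(\cG\otimes N_d)=0$.
\end{lemma}

\begin{proof}
Over $\A^1$, the map $g^n$ is a torsor under the $\F_p$-vector space $A_n=\ker(g^n)\subset\bar k$. We filter functions on its fibers by their degree as polynomials over $\F_p$. The graded pieces do not depend on a choice of origin. In the limit, $N_d$ is a quotient of $(A^\vee)^{\otimes d}$, where $A=\varprojlim A_n$ and $A^\vee$ is its continuous dual.

On $\bar k$ we have $g=\sigma-1$. So $\sigma-1$ is nilpotent on each $A_n$ and injective on $A$. Dually, it is locally nilpotent and surjective on $A^\vee$. For $m\geq 1$, the element $\sigma^m-1$ is a power of $\sigma-1$ times a unit of $\F_p[[\sigma-1]]$, so it is also surjective on $A^\vee$. If $N$ is a finite $\F_p[\Gal(\bar k/k)]$-module on which $\sigma^m$ is trivial, then $\sigma^m-1$ is surjective on $N\otimes A^\vee$, and therefore so is $\sigma-1$. By direct limits, $(N\otimes A^\vee)_\sigma=0$ for every discrete $N$. Now $\Hb^i(\cG\otimes N_d)=\Hb^i(\cG)\otimes N_d$ is a quotient of a module of this form, which proves the first vanishing. The second follows from \eqref{E:HS}, since $\Hb^2$ vanishes on $p$-torsion sheaves \cite[X, 5.2]{SGA4}.
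\end{proof}

\begin{proposition}\label{P:finite}
Let $K$ be a totally real $\Gamma$-extension that is unramified at $B$.
\begin{enumerate}
\item For every finite $\F_\ell[\Gamma]$-module $W$, the group $H^2_c(U_\infty,W)$ is finite.
\item For every constructible $\F_\ell$-sheaf $\cS$ on $\PP^1_k$ with finite support, $H^1(\cS\otimes\cC)$ is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $\ell\neq p$. By Lemmas~\ref{L:artinian} and \ref{L:semilinear}, for any constructible $\cG$ the cokernel of $\sigma^2-1$ on $\Hb^i(\cG\otimes\cC)$ is finite. Hence so is its quotient $\Hb^i(\cG\otimes\cC)_\sigma$. With \eqref{E:HS}, this proves (2). It also proves (1), because each $\Hb^2(j_!W\otimes\cC_n)=H^2_c(U_{n,\bar k},W)$ has dimension at most $\dim W$.

Suppose $\ell=p$. Since $j_!W$ vanishes at $\infty$, the sheaf $j_!W\otimes\cC$ is filtered with graded pieces $j_!W\otimes N_d$. By Lemma~\ref{L:AS}, $H^2(j_!W\otimes\cC)$ is then a quotient of the finite group $H^2(j_!W)$. Likewise, if $\cS$ is supported on $\A^1$, then $H^1(\cS\otimes\cC)=\Hb^0(\cS\otimes\cC)_\sigma$ is a quotient of $\Hb^0(\cS)_\sigma$. If $\cS$ is supported at $\infty$, then $\cS\otimes\cC=\cS$.
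\end{proof}

\section{Growth of the first cohomology}\label{S:infinite}

In this section, we show that the towers produce infinitely many unramified classes. When $\ell\ne p$, we need a preliminary pullback to make $1$ an eigenvalue of Frobenius.

\begin{proposition}\label{P:infinite}
Let $K$ be a totally real $\Gamma$-extension in which every place of degree dividing $6$ splits completely. If $\ell\neq p$, replace $K$ by its pullback along $t^{\ell^i}$ for a sufficiently large $i$. Then for every non-trivial simple $\F_\ell[\Gamma]$-module $V$, the map $H^1_c(U_\infty,V)\to H^1(U_\infty,V)$ has infinite image.
\end{proposition}

The pullback in the statement is a field by Lemma~\ref{L:disjoint}. It is still split at all places of degree dividing $6$, since $t^{\ell^i}$ preserves $\PP^1(\F_{q^6})$. In particular, it is unramified at $B$.

Throughout this section, $V$ is a non-trivial simple module and $\cF=j_*V$. So $\cF$ is locally constant outside $\Sigma$, it has no non-zero section with finite support, and $\Hb^0(\cF)=V^\Gamma=0$. For a constructible sheaf $\cG$, let $e(\cG)$ be the dimension of the generalized $1$-eigenspace of $\sigma$ on $\Hb^1(\cG)$.

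\begin{lemma}\label{L:count}
Suppose $\ell\ne p$. Let $Z\subset\PP^1$ be a non-empty finite closed set disjoint from $\Sigma$, and let $b$ be the inclusion of its complement. Let $f\colon\PP^1\to\PP^1$ have degree $d$ and be \'etale above $\PP^1\setminus Z$. Suppose the Galois group over $F$ of the Galois closure of $f$ has a normal Sylow $\ell$-subgroup of index at most $w$. Then
$$e(f^*\cF)\ \ge\ \frac{d}{w}\,e(b_!b^*\cF)-|f^{-1}(Z)(\bar k)|\dim V .$$
\end{lemma}

\begin{proof}
For a locally constant subquotient $\cL$ of $b^*f_*\F_\ell$, let $\cG(\cL)=b_!(b^*\cF\otimes\cL)$. Then $\Hb^0(\cG(\cL))=0$. Up to a Tate twist, $\Hb^2(\cG(\cL))$ is the space of coinvariants of $V\otimes\cL$ under the geometric fundamental group. By Lemma~\ref{L:disjoint}, the subgroup acting trivially on $\cL$ surjects onto $\Gamma$. As $V$ has no $\Gamma$-coinvariants, $\Hb^2(\cG(\cL))=0$. It follows that $e(\cG(\cL))$ is additive in short exact sequences of such $\cL$.

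Let $\Delta$ be a complement to the normal Sylow $\ell$-subgroup. That subgroup acts trivially on every simple module. So the multiplicity of the trivial sheaf as a composition factor of $b^*f_*\F_\ell$ is the dimension of the $\Delta$-invariants. This is the number of orbits of $\Delta$ on a fiber of $f$, which is at least $d/w$. Thus $e(\cG(b^*f_*\F_\ell))\geq (d/w)e(b_!b^*\cF)$.

Finally, $\cG(b^*f_*\F_\ell)$ is a subsheaf of $\cF\otimes f_*\F_\ell=f_*f^*\cF$. The quotient is supported on $Z$ and has total dimension $|f^{-1}(Z)(\bar k)|\dim V$, which bounds the kernel of the induced map on $\Hb^1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:infinite}]
Since $g^n$ is \'etale above $\Sigma$, the sheaf $(g^n)^*\cF$ is the direct image of $V$ from $U_n$. So $H^1(\cF\otimes\cC)$ injects into $H^1(U_\infty,V)$. By Proposition~\ref{P:finite}(2) applied to $\cF/j_!V$, the map $H^1_c(U_\infty,V)\to H^1(\cF\otimes\cC)$ has finite cokernel. It therefore suffices to show that $H^1(\cF\otimes\cC)$ is infinite.

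\emph{The case $\ell\ne p$.} We first apply Lemma~\ref{L:count} to the original $K$, with $f=t^{\ell^i}$, $Z=\{0,\infty\}$, and $w=\ell-1$. The stalks of $\cF$ at $0$ and $\infty$ inject into $\Hb^1(b_!b^*\cF)$, and $\sigma$ acts trivially on them because these places split completely. So
$$e(f^*\cF)\geq 2\left(\frac{\ell^i}{\ell-1}-1\right)\dim V.$$
Let $w_0=2|\GL_2(\F_\ell)|$. After the replacement of $K$ in the statement, we thus have $e(\cF)\ge 5w_0\dim V$ for all $V$.

Next we apply Lemma~\ref{L:count} with $f=g^n$ and $Z=B$. The relevant Galois group is a quotient of
$$\cE[\ell^n]\rtimes\bigl(\{\pm1\}\times\Gal(k(\cE[\ell^n])/k)\bigr).$$
The second factor is abelian, and its prime-to-$\ell$ part has order at most $w_0$, so we may take $w=w_0$. Since $\Hb^1(b_!b^*\cF)$ surjects onto $\Hb^1(\cF)$, we obtain
\begin{equation}\label{E:big}
e(\cF\otimes\cC_n)\geq 5\ell^{2n}\dim V-4\ell^{2n}\dim V\geq\ell^{2n}.
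\end{equation}

Let $D_n=\Hb^1(\cF\otimes\cC_n)$ and $D=\varinjlim D_n$. We have $D_n\subset H^1(\Pi_n,V)$, where $\Pi_n$ is the geometric fundamental group of the complement in $X_n$ of the preimage of $\Sigma$. The maps $\Pi_{n+1}\to\Pi_n$ are surjective by Lemma~\ref{L:disjoint}, so $D_n$ injects into $D$. By Lemmas~\ref{L:artinian} and \ref{L:semilinear}(2), there is an $m$ independent of $n$ such that $(\sigma^{2m}-1)^{2\ell^n}$ kills $D_n$. Hence the Jordan blocks of $\sigma$ on $D_n$ have size at most $4m\ell^n$. By \eqref{E:big}, we get $\dim D_n^\sigma\geq\ell^n/(4m)$. So $D^\sigma$ is infinite, and $H^1(\cF\otimes\cC)$ surjects onto it.

\emph{The case $\ell=p$.} Let $\cF'$ be the extension by zero of $\cF|_{\A^1}$. The kernel of $H^1(\cF'\otimes\cC)\to H^1(\cF\otimes\cC)$ is a quotient of the stalk $V$ at $\infty$, so it suffices to treat $\cF'$. We have $H^0(\cF'\otimes N_d)=0$, so for $d\geq 1$ Lemma~\ref{L:AS} gives exact sequences
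\begin{multline*}
0\to H^1(\cF'\otimes\cC^{\le d-1})\to H^1(\cF'\otimes\cC^{\le d})\to H^1(\cF'\otimes N_d)\\
\to H^2(\cF'\otimes\cC^{\le d-1})\to H^2(\cF'\otimes\cC^{\le d})\to0 .
\end{multline*}
Therefore
$$\dim H^1(\cF'\otimes\cC)\geq\sum_{d\geq1}\dim H^1(\cF'\otimes N_d)-\dim H^2(\cF').$$
The stalk $V$ at $\infty$ injects into $\Hb^1(\cF')$, with trivial action of $\sigma$. By \eqref{E:HS}, the $d$th summand is then at least $\dim N_d^\sigma$. The stalk of $\cC$ at $0$ is the space of locally constant functions on $A$. It has infinitely many $\sigma$-invariants, for instance the indicator functions of the kernels of $A\to A_n$. So $\sum_d\dim N_d^\sigma$ is infinite, as required.
\end{proof}

\section{Embedding problems with $\ell$-group kernel}\label{S:embed}

In this section, we prove the following result, from which our other theorems will follow by group theory.

\begin{theorem}\label{T:ell}
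Let $K$ be a totally real $\Gamma$-extension and $P$ a finite $\ell$-group with an action of $\Gamma$. Let $\cI$ be a conjugation-stable set of subgroups of $P\rtimes\Gamma$ such that
\begin{enumerate}
\item each $I\in\cI$ projects injectively into an inertia group of $K$,
\item each subgroup of an inertia group of $K$, viewed inside $\Gamma\subset P\rtimes\Gamma$, is in $\cI$, and
\item the members of $\cI$ generate $P\rtimes\Gamma$.
\end{enumerate}
Then there is a totally real $P\rtimes\Gamma$-extension $L$ such that $L^P$ is a pullback of $K$ and the set of inertia groups of $L$ is exactly $\cI$.
\end{theorem}

\subsection{A first pullback}\label{S:first}
Let $I\in\cI$ be non-trivial. Its image $\bar I\subset\Gamma$ lies in the inertia group of some place $w$ of $K$, which is not above $\infty$. Let $M_I$ be a finite unramified extension of the fixed field of $\bar I$ in the completion $K_w$. Then $K_wM_I/M_I$ is totally ramified with group $\bar I$. We choose the $M_I$ so that their residue degrees $d_I$ over $k$ are distinct and greater than $6$. Choose a place $v_I$ of $F$ of degree $d_I$ and a continuous $k$-isomorphism from $M_I$ to the completion of $F$ at $v_I$. Let $t_I$ be the image of $t\in M_I$, which is integral.

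By the Chinese remainder theorem, there is a polynomial $h$ prime to $t^{q^6}-t$, of degree greater than $q^6$ and prime to $p|\Gamma|$, such that $f=h/(t^{q^6}-t)$ is as close as we like to $t_I$ at each $v_I$. Then $f$ is separable, and $K_f$ is a field because $\deg f$ is prime to $|\Gamma|$. Every place of degree dividing $6$ is a pole of $f$, so it splits completely in $K_f$. By Krasner's lemma, $K_f$ has a place above $v_I$ whose decomposition and inertia groups both equal $\bar I$.

We replace $K$ by $K_f$, and then make the replacement in Proposition~\ref{P:infinite}, which is \'etale above the $v_I$. Condition (2) still holds. So we may assume that the conclusions of Propositions~\ref{P:finite} and \ref{P:infinite} hold for $K$, and that for each non-trivial $I\in\cI$ there is a place $s_I\in\Sigma$ and a chosen place of $K$ above it with decomposition and inertia groups equal to $\bar I$. We call the $s_I$ the \emph{special} places, and write $\Gamma_s=\bar I$ for $s=s_I$. The field $K$ is now fixed for the rest of the section.

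\subsection{Torsors with boundary conditions}
In this subsection and the next, $P$ denotes any finite $\ell$-group with an action of $\Gamma$. Isomorphism classes of $P$-torsors on $U_n$ correspond to $P$-conjugacy classes of lifts $\pi_1(U_n)\to P\rtimes\Gamma$ of the given map to $\Gamma$. For $v\in S_n$, let $F_v$ be the fraction field of the henselization of $X_n$ at $v$. A \emph{boundary condition} $\beta$ for $P$ is a choice of $P$-torsor $\beta_v$ over $F_v$ for each $v\in S_n$. A \emph{torsor with boundary $\beta$} is a $P$-torsor on $U_n$ together with an isomorphism to $\beta_v$ over each $F_v$. The following is standard obstruction theory.

\begin{lemma}\label{L:obs}
Let $Z\subset P$ be a central $\Gamma$-stable subgroup, $\beta$ a boundary condition for $P$, and $Y$ a $P/Z$-torsor with boundary $\beta/Z$. There is a class $o(Y,\beta)\in H^2_c(U_n,Z)$ that vanishes if and only if $Y$ is induced from a $P$-torsor with boundary $\beta$. It is compatible with pullback in the tower and with $\Gamma$-equivariant homomorphisms of pairs $(P,Z)\to(P',Z')$.
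\end{lemma}

\begin{proof}
To each \'etale $X'\to X_n$, attach the groupoid of lifts of $Y$ to a $P$-torsor on $X'\times_{X_n}U_n$ with boundary $\beta$, compatibly with the boundary isomorphisms of $Y$. This is a stack on $X_n$. Over $U_n$, lifts exist locally and any two are locally isomorphic. The same is true near $v\in S_n$, since $\beta_v$ is a lift over $F_v$, every lift is identified with it over $F_v$, and these data spread out to an \'etale neighborhood of $v$. The automorphisms of a lift are the sections of $Z$ that are trivial over the fields $F_v$. So the stack is a gerbe banded by the extension by zero of $Z$. We let $o(Y,\beta)$ be its class \cite[IV.3.4]{Giraud}. Pullbacks and homomorphisms of pairs induce morphisms of these gerbes, which gives the compatibilities.
\end{proof}

\subsection{Shrinking}
We will induct over groups that carry a list of desired inertia groups.

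\begin{definition}
A \emph{mark} for $P$ is a pair $(s,c)$, where $s$ is a special place and $c\colon\Gamma_s\to P$ is a $1$-cocycle. Its \emph{graph} is the subgroup $\{c(\gamma)\gamma\mid\gamma\in\Gamma_s\}$ of $P\rtimes\Gamma$. By inflation, $c$ defines a $P$-torsor $\beta(s,c)$ over $F_s$, and hence over $F_v$ for every $v\in S_n$ above $s$. A \emph{marked group} is a group $P$ with a finite indexed family of marks whose graphs normally generate $P\rtimes\Gamma$.

A \emph{realization} of a marked group is a $P$-torsor $Y$ on some $U_n$, together with a labeling of some of the places of $S_n$ by marks, such that
\begin{enumerate}
\item every mark in the family is used as a label,
\item if $v$ is labeled $(s,c)$, then $v$ is above $s$ and $Y$ is isomorphic to $\beta(s,c)$ over $F_v$,
\item if $v\in S_n$ is unlabeled, then $Y$ is trivial over $F_v$, and
\item the map $\pi_1(U_n)\to P\rtimes\Gamma$ is surjective.
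\end{enumerate}
\end{definition}

Since the tower is \'etale above $\Sigma$, condition (2) implies that the image of inertia at a labeled place is conjugate to the graph of its label. The place $\infty$ is unlabeled, so a realization defines a totally real $P\rtimes\Gamma$-extension of the function field of $X_n$, ramified only above $\Sigma$. By Lemma~\ref{L:disjoint}, a realization therefore pulls back to a realization at every higher level.

\begin{proposition}\label{P:realize}
Every marked group has a realization.
\end{proposition}

\begin{proof}
Let $P_1=P$ and $P_{i+1}=P_i^\ell[P_i,P]$. We induct on the least $r\geq 1$ with $P_{r+1}=1$, for all marked groups at once. Let $(s_i,c_i)$ be the marks.

\emph{The case $r=1$.} Here $P$ is an $\F_\ell[\Gamma]$-module, and we have exact sequences
\begin{equation}\label{E:les}
H^1_c(U_n,P)\to H^1(U_n,P)\to\bigoplus_{v\in S_n}H^1(F_v,P)\to H^2_c(U_n,P).
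\end{equation}
Let $N=|H^2_c(U_\infty,P)|$. By Lemma~\ref{L:places}, at some level we can choose distinct places $v_{i,m}$ above $s_i$, for all $i$ and all $1\le m\le N$. Let $\beta^m$ be the boundary condition that is $\beta(s_i,c_i)$ at $v_{i,m}$ for each $i$, and trivial elsewhere. By the pigeonhole principle, there is a non-empty set $J$ such that $\sum_{m\in J}\beta^m$ maps to zero in $H^2_c(U_\infty,P)$. So at some higher level this sum is the image of a class $y\in H^1(U_n,P)$. For every $\eta\in H^1_c(U_\infty,P)$, the class $y+\eta$ satisfies (1)--(3) at any level where $\eta$ is defined. We will choose $\eta$ so that it satisfies (4).

Let $E'\subset P\rtimes\Gamma$ be the image of the map given by $y+\eta$, which surjects onto $\Gamma$. If $E'$ is a proper subgroup, then $E'\cap P$ lies in the kernel of a surjection $\lambda\colon P\to V$ to a simple module. If $\Gamma$ acted trivially on $V$, then $E'\ker\lambda$ would be a proper normal subgroup containing a conjugate of each graph, which is impossible. So $V$ is non-trivial, and $\lambda_*(y+\eta)$ is inflated from the finite group $H^1(\Gamma,V)$.

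Fix such a $\lambda$. The map $H^1_c(U_\infty,P)\to H^1_c(U_\infty,V)$ has finite cokernel, by Proposition~\ref{P:finite}(1) for $\ker\lambda$. By Proposition~\ref{P:infinite}, the map $H^1_c(U_\infty,P)\to H^1(U_\infty,V)/H^1(\Gamma,V)$ then has infinite image. So the $\eta$ for which $\lambda_*(y+\eta)$ is inflated lie in a single coset of a subgroup of infinite index. There are finitely many $\lambda$ up to isomorphism, and a group is not a finite union of cosets of subgroups of infinite index. Thus a suitable $\eta$ exists.

\emph{The case $r\geq2$.} Choose $d\geq 1$ so that the $(d+1)$st power of the augmentation ideal of $\F_\ell[P]$ is zero, and choose
$$N>(\ell-1)\,d\,\dim H^2_c(U_\infty,P_r).$$
Consider the product of copies of $P$ indexed by the subsets $J\subset\{1,\dots,N\}$, with the diagonal action of $\Gamma$. For $1\leq m\leq N$ and $u\in P$, let $\iota_m(u)$ be the element whose $J$th coordinate is $u$ if $m\in J$ and $1$ otherwise. Let $Q$ be the subgroup generated by all the $\iota_m(P)$, and let $\epsilon_J\colon Q\to P$ be the $J$th projection. Thus $\epsilon_J\iota_m$ is the identity if $m\in J$ and is trivial otherwise. We have $Q_{r+1}=1$ and $\epsilon_J(Q_r)\subset P_r$.

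Give $Q$ the marks $(s_i,\iota_mc_i)$ for all $i$ and $m$. The normal closure of their graphs contains each $\iota_m(P)\rtimes\Gamma$, so $Q$ is a marked group. With the induced marks, so is $Q/Q_r$. By induction, $Q/Q_r$ has a realization $Y$. Its labeling defines a boundary condition $\beta$ for $Q$, namely $\beta(s_i,\iota_mc_i)$ at places labeled by the mark of index $(i,m)$, and the trivial torsor elsewhere. We choose isomorphisms making $Y$ a torsor with boundary $\beta/Q_r$, and let $o\in H^2_c(U_\infty,Q_r)$ be the image of the class from Lemma~\ref{L:obs}.

We claim that $(\epsilon_J)_*o\in H^2_c(U_\infty,P_r)$ is a polynomial of degree at most $d$ in the variables $\xi_1,\dots,\xi_N$, where $\xi_m$ is $1$ if $m\in J$ and $0$ otherwise. If $u=\prod_\nu\iota_{m_\nu}(u_\nu)\in Q_r$, then in $\F_\ell[P]$ we have
$$\epsilon_J(u)=\prod_\nu\bigl(1+\xi_{m_\nu}(u_\nu-1)\bigr),$$
which has degree at most $d$. Apply the linear map $\F_\ell[P]\to P_r$ that sends each element of $P_r$ to itself and the other elements of $P$ to zero. This shows that $\epsilon_J(u)$ has degree at most $d$ as a function with values in the vector space $P_r$. A function on $\{0,1\}^N$ has a unique multilinear expansion, so $J\mapsto\epsilon_J|_{Q_r}$ has degree at most $d$ as a function with values in $\Hom_\Gamma(Q_r,P_r)$. The claim follows, since $\phi\mapsto\phi_*o$ is linear on this space.

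Our polynomial vanishes for $J=\emptyset$. Substituting $\xi_m=\zeta_m^{\ell-1}$ gives a system of equations in $\zeta_1,\dots,\zeta_N\in\F_\ell$ whose degrees sum to less than $N$. By the Chevalley--Warning theorem, it has a non-zero solution. So there is a non-empty $J$ with $(\epsilon_J)_*o=0$.

By Lemma~\ref{L:obs}, at some higher level the $P/P_r$-torsor $(\epsilon_J)_*Y$ lifts to a $P$-torsor with boundary $(\epsilon_J)_*\beta$. We give a place with label $(i,m)$ the new label $i$ if $m\in J$, and no label otherwise. Then (1)--(3) hold. Since $\epsilon_J$ is surjective, the image of the fundamental group surjects onto $(P/P_r)\rtimes\Gamma$. As $P_r$ lies in the Frattini subgroup of $P$, this gives (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:ell}]
We make the pullbacks of Section~\ref{S:first}. Each non-trivial $I\in\cI$ is the graph of a cocycle $c_I\colon\bar I\to P$, and the marks $(s_I,c_I)$ make $P$ a marked group. Let $L$ be the extension given by a realization. Its inertia groups at the labeled places are exactly the non-trivial members of $\cI$. At any other place, its inertia groups are conjugate to subgroups of inertia groups of $K$ inside $\Gamma$, and so they lie in $\cI$.
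\end{proof}

\section{Solvable groups and proofs of the main theorems}\label{S:solvable}

In this section, we apply Theorem~\ref{T:ell} repeatedly, with varying $\ell$.

\begin{proof}[Proof of Theorem~\ref{T:iff}]
Let $\cI(H)$ be the set of subgroups of $H\rtimes\Gamma$ that project injectively into an inertia group of $K$. If $H$ occurs over a pullback of $K$, then the inertia groups of the resulting $H\rtimes\Gamma$-extension lie in $\cI(H)$. So $\cI(H)$ generates, by Lemma~\ref{L:disjoint}.

Conversely, suppose $\cI(H)$ generates. We show by induction on $|H|$ that there is a totally real $H\rtimes\Gamma$-extension $L$, with $L^H$ a pullback of $K$, whose set of inertia groups is $\cI(H)$. Then $L/L^H$ is unramified. If $|H|$ is $1$ or a prime power, this is Theorem~\ref{T:ell}. Otherwise write $H=P\times H'$, with $P$ a non-trivial Sylow subgroup. Each member of $\cI(H)$ maps isomorphically onto a member of $\cI(H')$. So $\cI(H')$ generates $H'\rtimes\Gamma$, and by induction it is the set of inertia groups of a suitable $H'\rtimes\Gamma$-extension $L'$. Theorem~\ref{T:ell} now applies to $L'$, $P$, and $\cI(H)$.
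\end{proof}

We say a group $W$ is \emph{built from} a subgroup $\Gamma$ if there are groups $\Gamma=W_0,W_1,\dots,W_m=W$ with $W_i=P_i\rtimes W_{i-1}$, where each $P_i$ has prime power order. There is then a projection $W\to\Gamma$.

\begin{proposition}\label{P:built}
Let $K$ be a totally real $\Gamma$-extension, let $W$ be built from $\Gamma$, and let $E$ be the normal closure of $\Gamma$ in $W$. There is a totally real $E$-extension $L$ such that the subfield cut out by $E\to\Gamma$ is a pullback of $K$, and every inertia group of $L$ is conjugate in $W$ to a subgroup of $\Gamma$.
\end{proposition}

\begin{proof}
We induct on $m$, the case $m=0$ being trivial. Write $W=P_m\rtimes W'$, and let $E'$ and $L'$ be the group and field obtained for $W'$. The subgroup $[P_m,E']\rtimes E'$ is generated by the $P_m$-conjugates of $E'$. It is normalized by $P_m$ and by $W'$, contains $\Gamma$, and is contained in $E$. So it equals $E$. Let $\cI$ be the set of $P_m$-conjugates of subgroups of inertia groups of $L'$. This set is stable under conjugation by $E$, and it generates $E$ because the inertia groups of $L'$ generate $E'$. We conclude by applying Theorem~\ref{T:ell} to $L'$, $[P_m,E']$, and $\cI$.
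\end{proof}

The next lemma is an equivariant form of the usual reduction in Shafarevich's theorem.

\begin{lemma}\label{L:ore}
Let $\Gamma$ act on a solvable group $H$ of order prime to $|\Gamma|$. Then $H$ is an equivariant quotient of an iterated semidirect product $\widetilde H=P_m\rtimes(\cdots\rtimes(P_2\rtimes P_1))$ on which $\Gamma$ acts, where each $P_i$ is $\Gamma$-stable and has prime power order.
\end{lemma}

\begin{proof}
We induct on $|H|$. The Fitting subgroup $N$ of $H$ is the direct product of its Sylow subgroups, so we are done if $N=H$. Otherwise, choose a non-trivial characteristic subgroup $M/N$ of $H/N$ whose order is a power of a prime $\ell$. As the action is coprime, $M$ has a $\Gamma$-stable Sylow $\ell$-subgroup $D$ \cite[Theorem 3.23]{Isaacs}. The normalizer $H_1$ of $D$ in $H$ is $\Gamma$-stable, and it is proper because $D\not\subset N$. The Frattini argument gives $H=MH_1=NH_1$. So we may take $\widetilde H=N\rtimes\widetilde H_1$.
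\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:any}]
By Lemma~\ref{L:ore} with the trivial group acting, we may assume that $G$ is an iterated semidirect product of groups of prime power order. The Galois closure $\widetilde K$ of $K$ is totally real. Let $\Gamma$ be its group, acting on the set $\Omega$ of embeddings of $K$ into $\widetilde K$, and let $\Gamma_\omega$ be the stabilizer of the inclusion $\omega$. The wreath product $W=G^\Omega\rtimes\Gamma$ is built from $\Gamma$. Let $E$ and $L$ be given by Proposition~\ref{P:built}, so that $L$ contains a pullback $\widetilde K_f$.

Let $W_\omega=G^\Omega\rtimes\Gamma_\omega$, so $\Gal(L/K_f)=E\cap W_\omega$. Taking the coordinate at $\omega$ gives a homomorphism $\theta\colon W_\omega\to G$ that kills $\Gamma_\omega$. Choose $\gamma\in\Gamma$ with $\gamma\omega\ne\omega$. If $u\in G^\Omega$ is supported at $\omega$, then $u\gamma u^{-1}\gamma^{-1}$ lies in $E\cap W_\omega$ and maps to $u_\omega$. So $\theta$ defines a $G$-extension of $K_f$ inside $L$. Each inertia group of $L$ lies in $u\Gamma u^{-1}$ for some $u\in G^\Omega$. Its intersection with $W_\omega$ then lies in $u\Gamma_\omega u^{-1}\subset\ker\theta$, so this $G$-extension is unramified.
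\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quad}]
Let $k$ be the constant field of $F_0$. By Theorem~\ref{T:any}, applied to any quadratic extension of $F$ split at $\infty$, there are totally real fields $L_1\supset K_1\supset F$ with $[K_1:F]=2$ and $L_1/K_1$ an unramified $G$-extension.

Let $w\notin T$ be a place of $F_0$ of large degree. By Riemann--Roch, there is an $h\in F_0$ with polar divisor $w+\sum_{v\in T}v$. Since $F_0$ has places of every large degree, we can arrange that $[F_0:k(h)]$ is prime to $p[L_1:F]$. Then the base change $L$ of $L_1$ along $t\mapsto h$ is a field, and it remains one over $\bar k$. It is an unramified $G$-extension of the base change $K$ of $K_1$. The places of $T$ lie above $\infty$, so they split completely in $L$.

Given finitely many such $K$, we enlarge $T$ to include a non-split place for each of them, and obtain a new one.
\end{proof}

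\begin{proof}[Proof of Theorem~\ref{T:equiv}]
The conjugates of the inertia groups of $K$ generate $[H,\Gamma]\rtimes\Gamma=H\rtimes\Gamma$. So if $H$ is nilpotent, it occurs over a pullback of $K$ by Theorem~\ref{T:iff}. If $H$ is solvable of order prime to $|\Gamma|$, we apply Proposition~\ref{P:built} to $W=\widetilde H\rtimes\Gamma$, with $\widetilde H$ from Lemma~\ref{L:ore}. The group $E$ surjects onto the normal closure of $\Gamma$ in $H\rtimes\Gamma$, which is the whole group. The corresponding subfield of $L$ has all its inertia groups in conjugates of $\Gamma$, so again $H$ occurs over a pullback of $K$. We get infinitely many pullbacks by the base changes in the proof of Theorem~\ref{T:quad}, with $F_0=F$ and $\infty\in T$.

It remains to construct a totally real extension with any given solvable group. By Lemma~\ref{L:ore} and induction, it suffices to pass from a totally real $\Gamma_1$-extension $K_1$ to a totally real $P\rtimes\Gamma_1$-extension, where $m=|P|$ is a prime power. For a prime $\fp$ of $k[t]$, the maximal totally real abelian extension of conductor dividing $\fp^i$ has group $(k[t]/\fp^i)^\times/k^\times$, and it is totally ramified at $\fp$. We can choose $\fp$ unramified in $K_1$, and $i$, so that this group has a cyclic quotient $C_m$. Taking the compositum with $K_1$ gives a totally real $\Gamma_1\times C_m$-extension that has $C_m$ as an inertia group. Let $C_m$ act trivially on $P$. Then $P\rtimes(\Gamma_1\times C_m)$ is generated by the inertia groups in $\Gamma_1\times C_m$ and the graphs of the homomorphisms $C_m\to P$. By Theorem~\ref{T:iff}, it is the group of a totally real extension, and it has $P\rtimes\Gamma_1$ as a quotient.
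\end{proof}

\end{document}
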